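\documentclass[draftclsnofoot,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Esep}{E_D^{\mathrm{sep}}}
\allowdisplaybreaks

\title{One Bit Can Lock Any Amount of\\ Distillable Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

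\begin{document}
\maketitle

\begin{abstract}
This paper studies how strongly the two-way distillable entanglement of a quantum state can depend on a small subsystem. An entanglement measure is lockable if discarding one qubit can lower it by an arbitrarily large amount. Whether distillable entanglement is lockable was left open in 2004, with the expectation that it is not. It is shown here to be lockable in an extreme form. For every $R$ and $\eps>0$ there is a finite-dimensional state, containing a classical bit of entropy at most $\eps$, that yields $R$ ebits per copy with the bit and at most $\eps$ ebits per copy without it. The upper bound holds for all separable operations, and it cannot be improved to zero. The proof treats the entanglement in the state as an extra edge of small capacity, and removes it by the exchange between small resources and exponentially small probabilities that links edge removal to strong converses. As an application, one output bit can raise the two-way assisted quantum capacity of a channel from nearly zero to any prescribed value.
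\end{abstract}

\section{Introduction}

Consider two distant parties who share many copies of a quantum state, and who may perform arbitrary local operations and exchange classical messages in both directions (LOCC). The largest rate at which they can produce maximally entangled qubit pairs, or ebits, is the distillable entanglement $E_D$ \cite{BDSW}. Since $E_D$ is very hard to evaluate, it is natural to ask a more modest question: how much of it can be lost when one party discards a single qubit? Following the discovery that one bit can lock an unbounded amount of classical correlation \cite{DHLST}, Horodecki, Horodecki, Horodecki and Oppenheim \cite{HHHOlock} showed that the loss is unbounded for the entanglement of formation, the entanglement cost and the logarithmic negativity, and bounded for the relative entropy of entanglement. They expected a bounded loss for $E_D$ as well. Squashed entanglement was then found to be lockable \cite{CW}. The question for $E_D$, together with its analogue for secret key, is Problem~25 in the list of open quantum problems \cite{OQP}. Later work proved non-lockability in special cases, such as the key of irreducible private states \cite{HSKSY}.

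The difficulty lies in the converse. Locking requires a state with small $E_D$ that is one bit away from a state with large $E_D$. Neither the relative entropy of entanglement nor the Rains bound \cite{Rains} can certify this, because one bit barely changes them; see \cite{Lami} for recent work on the latter. New converses have recently produced entangled states without distillable key \cite{OpenAI} and undistillable states with negative partial transpose \cite{Faisal}. These show that a rate is exactly zero, whereas a state that one bit unlocks to a large rate is always distillable (Proposition~\ref{prop:zero}). The earlier converse closest to ours bounds $E_D$ by how well the state can be distinguished from a separable one by local measurements \cite{Piani,CF}. For two-way protocols on many copies this quantity is itself hard to bound, since entanglement in some copies may assist the measurement of others.

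We approach this obstacle through the work of Kosut and Kliewer on edge removal in classical networks \cite{KK}. Their starting point, which for noiseless networks goes back to \cite{Gu}, is that an edge carrying $\ell$ bits can be deleted at the cost of a factor $2^{-\ell}$ in the probability of success. Hence any bound that decays at a larger exponential rate survives the presence of the edge. We let the entanglement in the state play the part of the edge, and apply this principle twice. We also borrow the sequential device behind their causal version of Marton's proof of the blowing-up lemma \cite{Marton}, in which some symbols are overwritten and the others are drawn given the altered past. (Blowing-up arguments for quantum strong converses appear in \cite{BT}.) The contributions are the following.
\begin{enumerate}
\item We prove that two-way distillable entanglement is lockable, which settles the entanglement part of Problem~25. In fact, a classical bit of arbitrarily small entropy can take $E_D$ from arbitrarily small to arbitrarily large.
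\item We give a converse that holds for all separable operations on arbitrarily many copies. It is close to zero on states whose distillable key, squashed entanglement and regularized Rains bound are all large.
\item We show that the two-way assisted quantum capacity of a channel can be locked in the same way by one output bit.
\item We show that the rate without the bit cannot be exactly zero.
\end{enumerate}

The construction rests on a simple imbalance. Each copy of the state can be ``opened'' by spending $c$ ebits. A fraction $\lambda$ of the copies are active and return $2c$ ebits, and the others return nothing. The lock bit says whether a copy is active. Parties who know it open only active copies and gain $\lambda c$ ebits per copy. For small $\lambda$, parties who open copies blindly lose more than they gain. Most of the work is to prove that no collective strategy can find the active copies more cheaply.

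Sec.~\ref{sec:model} gives the definitions, the main theorem and the construction. Sec.~\ref{sec:with} contains the protocol that uses the bit, and Sec.~\ref{sec:without} the converse without it. Applications follow in Sec.~\ref{sec:apps}, and Sec.~\ref{sec:conclusions} closes with open problems.

\section{Model and Definitions}\label{sec:model}

We first define distillation rates and relate them to hypothesis tests. We then state the main theorem and describe the states that prove it.

\emph{Notation:} We write $[1:n]=\{1,\ldots,n\}$, and $x_J$ for the entries of a vector $\bx$ indexed by a set $J$. Logarithms are binary unless written $\ln$. The binary entropy function is $h$, and $H$ is the Shannon or von Neumann entropy. All Hilbert spaces have finite dimension. The projector onto $K^{-1/2}\sum_{j=1}^K|j,j\rangle$ is $\Psi_K$, and $X^\Gamma$ is the partial transpose of $X$ on all of Bob's systems.

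\subsection{Distillation Model}

\begin{definition}
A \emph{separable operation} is a trace-preserving completely positive map whose Kraus operators are tensor products of an operator of Alice and an operator of Bob. A \emph{separable test} is a finite family of nonzero positive semidefinite operators $M_o$ for Alice and $M'_o$ for Bob with $\sum_o M_o\otimes M'_o=I$, together with a set $\calA$ of outcomes $o$ on which the test accepts.
\end{definition}

\begin{definition}
A rate $R$ is \emph{achievable} for a bipartite state $\rho$ if there are LOCC operations $\Lambda_n$ with $\Tr[\Psi_K\Lambda_n(\rho^{\otimes n})]\to1$, where $K=\lceil 2^{nR}\rceil$. The supremum of achievable rates is $E_D(\rho)$. Allowing all separable operations gives $\Esep(\rho)$.
\end{definition}

Every LOCC operation is separable, whatever its number of rounds, so $E_D\le\Esep$. The following standard reduction (cf.~\cite{Piani,CF}) is proved in Appendix~\ref{app:test}.

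\begin{proposition}\label{prop:test}
Let $\sigma$ be a separable state on the same systems as $\rho$, and let $0<R<\Esep(\rho)$. There is a sequence of separable tests that accept $\rho^{\otimes n}$ with probability tending to $1$, and accept $\sigma^{\otimes n}$ with probability at most $2^{1-nR}$.
\end{proposition}

\subsection{Locking}

\begin{definition}
An entanglement measure $E$ is \emph{lockable} if $E(\hat\rho)-E(\Tr_L\hat\rho)$ is unbounded over states $\hat\rho_{LAB}$, where Alice holds $LA$, Bob holds $B$, and $L$ is a qubit.
\end{definition}

Our main result is as follows.

\begin{theorem}\label{thm:main}
For every $R>0$ and $\eps>0$ there is a state $\hat\rho_{LAB}$, in which $L$ is a classical bit with $H(L)\le\eps$, such that $\rho=\Tr_L\hat\rho$ satisfies
\begin{equation}
E_D(\hat\rho)\ge R\qquad\text{and}\qquad E_D(\rho)\le\Esep(\rho)\le\eps .
\end{equation}
\end{theorem}

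\begin{remark}
Since $L$ is classical, it does not matter which party holds it. If it is stored in the basis $|0\rangle\pm|1\rangle$, then measuring it in the computational basis leaves $(I/2)\otimes\rho$. So the theorem also covers locking by the measurement of one qubit, the other variant in \cite{HHHOlock}.
\end{remark}

\subsection{The States}

The construction has three free parameters: a power of two $k\ge4$, a number $\lambda\in(0,1/2]$, and a large integer $m$. Put
\begin{equation}
c=k\log k,\qquad r=2c,\qquad q=2^r,\qquad N=q^m .
\end{equation}
Let $\bbF$ be the field with $q$ elements, and $\chi:\bbF\to\{\pm1\}$ a nontrivial additive character. Let $\calX=\bbF^m$, with the product $x\cdot y=\sum_jx_jy_j$. Alice holds $A=A_1A_2A_3$ and Bob holds $B=B_1B_2B_3$, as summarized in Table~\ref{table}.

\begin{table}
\caption{Summary of the systems in one copy}\label{table}
\centering
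\begin{tabular}{c|c|l}
Systems & Local dimension & Contents\\ \hline
$A_1B_1$ & $k^k=2^c$ & A state $\tau_u$ that hides a label $u\in\{0,1\}^k$\\
$A_2B_2$ & $N$ & Strings $x,y\in\calX$, written in the basis labeled $u$\\
$A_3B_3$ & $q=2^{2c}$ & A maximally entangled state $\Phi_z$, with $z=x\cdot y$ if the copy is active
\end{tabular}
\end{table}

\emph{Hidden label:} Let $F$ be the swap on $\bbC^k\otimes\bbC^k$. For $b\in\{0,1\}$ and $u\in\{0,1\}^k$ define
\begin{equation}
\omega_b=\frac{I+(-1)^bF}{k^2+(-1)^bk},\qquad \tau_u=\omega_{u_1}\otimes\cdots\otimes\omega_{u_k}.
\end{equation}
These are the data hiding states of \cite{EW}; see also \cite{TDL}. The $\tau_u$ have orthogonal supports. Their average $\bar\tau$ is separable, because $(\omega_0+\omega_1)/2$ is the average of $U|1\rangle\langle1|U^\dagger\otimes U|2\rangle\langle2|U^\dagger$ over Haar-distributed unitaries $U$.

\emph{Locked strings:} We need $2^k$ bases such that no state is concentrated on a short list in more than a few of them. This is an uncertainty relation for random bases of the kind studied in \cite{HLSW,FHS}. A proof is in Appendix~\ref{app:bases}.

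\begin{proposition}\label{prop:bases}
For fixed $k$ and all large $m$, there are orthonormal bases $\{|x;u\rangle\}_{x\in\calX}$ of $\bbC^N$, one for each $u\in\{0,1\}^k$, with the following property. Write $[x;u]=|x;u\rangle\langle x;u|$. For any sets $\calL_u\subseteq\calX$ of size at most $2N^{3/4}$,
\begin{equation}\label{eq:bases}
\sum_u\sum_{x\in\calL_u}[x;u]\le 2I .
\end{equation}
\end{proposition}

\emph{Payload:} For $z\in\bbF$, let $\Phi_z$ be the projector onto $q^{-1/2}\sum_{s\in\bbF}\chi(sz)|s,s\rangle$. These states are orthogonal, and a local phase operation of Alice turns $\Phi_z$ into $\Phi_{z+z'}$. Their average $\bar\Phi=q^{-1}\sum_s|s,s\rangle\langle s,s|$ is separable.

Now let
\begin{equation}
\sigma(u,x,y,z)=(\tau_u)_{A_1B_1}\otimes[x;u]_{A_2}\otimes[y;u]_{B_2}\otimes(\Phi_z)_{A_3B_3}.
\end{equation}
With $u,x,y,z$ independent and uniform, the \emph{active} and \emph{inactive} states are
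\begin{equation}
\sigma_1=\bbE\,\sigma(u,x,y,x\cdot y),\qquad
\sigma_0=\bbE\,\sigma(u,x,y,z)=\bar\tau\otimes\frac IN\otimes\frac IN\otimes\bar\Phi .
\end{equation}
Thus $\sigma_1$ is a private state in the sense of \cite{HHHOkey}, and $\sigma_0$ is separable. The states of Theorem~\ref{thm:main} are
\begin{equation}\label{eq:states}
\hat\rho=\lambda|1\rangle\langle1|_L\otimes\sigma_1+(1-\lambda)|0\rangle\langle0|_L\otimes\sigma_0,
\qquad \rho=\lambda\sigma_1+(1-\lambda)\sigma_0 .
\end{equation}

\section{Distillation With the Bit}\label{sec:with}

The next theorem is proved by reinvesting entanglement, as in the breeding protocol of \cite{BBPSSW}. To obtain the first ebits we use the hashing inequality \cite{DW}, which states that $E_D(\xi_{AB})\ge H(\xi_B)-H(\xi_{AB})$ for every state $\xi$.

\begin{theorem}\label{thm:with}
We have $E_D(\sigma_1)\ge c$ and $E_D(\hat\rho)\ge\lambda c$.
\end{theorem}

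\begin{IEEEproof}
\emph{Opening a copy:} Suppose the parties hold $\sigma_1$ and $c$ ebits. Alice teleports $A_1$ to Bob, who measures $u$ without error and announces it. They measure $A_2$ and $B_2$ in the basis labeled $u$, obtaining $x$ and $y$. Bob announces $y$, and Alice removes the phase $x\cdot y$. They now hold exactly $2c$ ebits.

\emph{Starting the process:} Without any ebits, the parties can perform the same steps under the assumption that $u$ is the zero string. This leaves $A_3B_3$ in a state $\sum_zp(z)\Phi_z$ with $p(0)\ge2^{-k}>1/q$. Since $p$ is not uniform, the hashing inequality gives the positive rate $r-H(p)$. So for every $\eta>0$, some number $n_0$ of copies of $\sigma_1$ yields a state within trace distance $\eta$ of $c$ ebits.

The parties then open the remaining copies one after another. Each opening is exact on ideal inputs, and trace distance does not increase under channels. Hence $j\ge n_0$ copies yield at least $(j-n_0)c$ ebits to within trace distance $\eta$. This proves the first claim. For the second, Alice announces her lock bits. With probability tending to $1$, at least $(\lambda-\eta)n$ of the $n$ copies are active, and the protocol is applied to those.
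\end{IEEEproof}

\section{Distillation Without the Bit}\label{sec:without}

The following converse is the main step.

\begin{theorem}\label{thm:without}
For fixed $k$ and $\lambda$, the state $\rho$ in \eqref{eq:states} satisfies
\begin{equation}
\limsup_{m\to\infty}\Esep(\rho)\le\frac{8\lambda r(4+\lambda r)}{k-1}.
\end{equation}
\end{theorem}

By Proposition~\ref{prop:test}, it suffices to show that separable tests distinguish $\rho^{\otimes n}$ from $\sigma_0^{\otimes n}$ poorly. We will call a copy exposed if the outcome of the test confines $x$ or $y$ to a short list. Lemma~\ref{lem:disc} shows that the test learns almost nothing about the relation $z=x\cdot y$ in copies that are not exposed. Lemma~\ref{lem:inactive} shows that few inactive copies are exposed, and Lemma~\ref{lem:swap} transfers this bound to the active ones.

Throughout the section we fix $n$ and a separable test on $n$ copies. We put $\delta=48/m$, and take $m$ so large that Proposition~\ref{prop:bases} applies, $\delta\le1/2$, and $h(\delta)\le1/4$. We will use the fact that $[1:n]$ has at most $2^{nh(\delta)}$ subsets of size at most $\delta n$.

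\emph{Probability model:} Let $\bu,\bx,\by,\bz$ collect the variables of the $n$ copies, so that $u_i,x_i,y_i,z_i$ now belong to copy $i$. The outcome $o$ has conditional distribution
\begin{equation}
W(o|\bu,\bx,\by,\bz)=\Tr\Big[(M_o\otimes M'_o)\bigotimes_{i=1}^n\sigma(u_i,x_i,y_i,z_i)\Big].
\end{equation}
For $T\subseteq[1:n]$, let $\bbP_T$ be the law of $(\bu,\bx,\by,\bz,o)$ when $T$ is the set of active copies, and let $\bbE_T$ be the corresponding expectation. Under $\bbP_\emptyset$, which describes the input $\sigma_0^{\otimes n}$, the variables $\bu,\bx,\by,\bz$ are independent and uniform. Define
\begin{equation}\label{eq:w}
w_i=q\,1(z_i=x_i\cdot y_i)-1=\sum_{s\in\bbF\setminus\{0\}}\chi(sz_i)\,\chi(s\,x_i\cdot y_i).
\end{equation}
Then $0\le1+w_i\le q$, and
\begin{equation}\label{eq:density}
\bbP_T=\bbP_\emptyset\cdot\prod_{i\in T}(1+w_i).
\end{equation}
The input $\rho^{\otimes n}$ is described by the law $\bbP$ obtained by drawing a random active set $\calT$ that contains each index independently with probability $\lambda$.

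\emph{Removing the entanglement:} Let $D=q^{3n/2}$ be the dimension of $A_1^nA_3^n$. Define positive semidefinite $D\times D$ matrices $M_o(\bu,\bx)=\langle\bx;\bu|M_o|\bx;\bu\rangle$, where $|\bx;\bu\rangle=\bigotimes_i|x_i;u_i\rangle$, and similarly $M'_o(\bu,\by)$. Put
\begin{equation}
\pi(o)=\frac{\Tr M_o\,\Tr M'_o}{D^2N^{2n}},\qquad
\mu(\bx)=\frac{\Tr M_o(\bu,\bx)}{\Tr M_o},\qquad
\nu(\by)=\frac{\Tr M'_o(\bu,\by)}{\Tr M'_o}.
\end{equation}
All three are probability distributions; we suppress the dependence of $\mu$ and $\nu$ on $(o,\bu)$. Their product would be the law of $(o,\bx,\by)$ given $\bu$ if the first and third pairs of systems were replaced by maximally mixed states. The following lemma bounds the cost of this replacement by a factor that does not depend on $m$. It is our counterpart of the deletion of an edge in \cite{KK}, in a form that applies to signed averages. Such expansions are familiar in quantum communication complexity \cite{Kremer}.

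\begin{lemma}\label{lem:removal}
For each $(o,\bu,\bz)$ there are complex functions $f_\ell$ and $g_\ell$, of modulus at most $1$, such that
\begin{equation}
N^{-2n}\,W(o|\bu,\bx,\by,\bz)=D^2\,\pi(o)\,\mu(\bx)\,\nu(\by)\sum_{\ell=1}^{D^4}f_\ell(\bx)g_\ell(\by).
\end{equation}
\end{lemma}

\begin{IEEEproof}
We have $W=\Tr[(M_o(\bu,\bx)\otimes M'_o(\bu,\by))\,\xi]$, where the state $\xi=\bigotimes_i(\tau_{u_i}\otimes\Phi_{z_i})$ does not depend on $\bx$ or $\by$. The trace is a sum of $D^4$ products, each of one entry of $M_o(\bu,\bx)$, one of $M'_o(\bu,\by)$, and one of $\xi$. No entry of a positive semidefinite matrix exceeds its trace in modulus, and the three traces are $\mu(\bx)\Tr M_o$, $\nu(\by)\Tr M'_o$, and $1$.
\end{IEEEproof}

\emph{Exposed copies:} For $i\notin J$, let $\mu_i(\cdot|x_J)$ be the conditional distribution of $x_i$ given $x_J$ under $\mu$, taken to be uniform if $\mu(x_J)=0$. Let
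\begin{equation}
\calL_i(J)=\{x\in\calX:\mu_i(x|x_J)>N^{-3/4}\}.
\end{equation}
For $i\notin T$ define the list
\begin{equation}
\calL_i^T=\calL_i([1:i-1])\cup\calL_i(T\cup[1:i-1]),
\end{equation}
and define $\calL_i'^{\,T}$ in the same way from $\nu$ and $\by$. Summing $[x_j;u_j]$ over $x_j$ gives the identity for every $u_j$, so the marginal of $\mu$ on a set of copies depends only on the labels of those copies. Therefore:
\begin{itemize}
\item $|\calL_i^T|\le2N^{3/4}$ and $\calL_i^\emptyset\subseteq\calL_i^T$;
\item $\calL_i^T$ is determined by $o$, $u_i$, and the pairs $(u_j,x_j)$ with $j\in T\cup[1:i-1]$.
\end{itemize}
Put
\begin{equation}
G_i^T=1(x_i\notin\calL_i^T)\,1(y_i\notin\calL_i'^{\,T}).
\end{equation}
Copy $i$ is \emph{exposed} if $G_i^\emptyset=0$. Note that this implies $G_i^T=0$ for every $T$ not containing $i$.

The next lemma combines Lemma~\ref{lem:removal} with the discrepancy bound for inner products \cite{CG}.

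\begin{lemma}\label{lem:disc}
Let $S$ and $T$ be disjoint subsets of $[1:n]$ with $|S|>\delta n$, and let $e$ be a function of the outcome with values in $[0,1]$. Then
\begin{equation}\label{eq:disc}
\Big|\bbE_T\Big[e(o)\prod_{i\in S}w_iG_i^T\Big]\Big|\le q^{-2n}.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Expand each $w_i$ with $i\in S$ by \eqref{eq:w}. This gives at most $q^{|S|}$ terms, indexed by nonzero elements $(s_i)_{i\in S}$. By \eqref{eq:density} and Lemma~\ref{lem:removal}, each term is the average over uniform $(\bu,\bz)$ of
\begin{equation}\label{eq:term}
D^2\sum_o\pi(o)e(o)\sum_{\ell=1}^{D^4}\sum_{x_T,y_T}\mu(x_T)\nu(y_T)\prod_{i\in T}(1+w_i)\prod_{i\in S}\chi(s_iz_i)\;\Delta ,
\end{equation}
where
\begin{align}
\Delta&=\sum_{x_S,y_S}\phi(x_S)\,\phi'(y_S)\prod_{i\in S}\chi(s_i\,x_i\cdot y_i),\\
\phi(x_S)&=\sum_{x_{(S\cup T)^c}}\mu(x_{T^c}|x_T)\,f_\ell(\bx)\prod_{i\in S}1(x_i\notin\calL_i^T),
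\end{align}
and $\phi'$ is defined likewise from $\nu$, $g_\ell$ and Bob's lists. Clearly $\|\phi\|_1\le1$. We also have
\begin{align}
|\phi(x_S)|&\le\sum_{x_{(S\cup T)^c}}\ \prod_{i\notin T}\mu_i(x_i|x_{T\cup[1:i-1]})\prod_{i\in S}1(x_i\notin\calL_i^T)\label{eq:c1}\\
&\le N^{-3|S|/4}\sum_{x_{(S\cup T)^c}}\ \prod_{i\notin S\cup T}\mu_i(x_i|x_{T\cup[1:i-1]})\label{eq:c2}\\
&=N^{-3|S|/4},\label{eq:c3}
\end{align}
where \eqref{eq:c1} is the chain rule and \eqref{eq:c2} uses the definition of $\calL_i^T$. For \eqref{eq:c3}, the product in \eqref{eq:c2} is the law of a sequence generated in increasing order of $i$, with the symbols in $S\cup T$ overwritten by fixed values and every other symbol drawn given the resulting past. It therefore sums to one.

It follows that $\|\phi\|_2\le N^{-3|S|/8}$, and the same bound holds for $\phi'$. For $s\ne0$, the $N\times N$ matrix with entries $\chi(s\,x\cdot y)$ has orthogonal rows, so its operator norm is $N^{1/2}$. Hence
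\begin{equation}
|\Delta|\le N^{|S|/2}\|\phi\|_2\|\phi'\|_2\le N^{-|S|/4}.
\end{equation}
Thus \eqref{eq:term} has modulus at most $D^6q^{|T|}N^{-|S|/4}$. Since $D^6=q^{9n}$ and $|S|+|T|\le n$, the left side of \eqref{eq:disc} is at most $q^{10n-m|S|/4}$. Finally, $m|S|/4>m\delta n/4=12n$.
\end{IEEEproof}

We now remove the entanglement a second time. Here the cost must be counted more carefully, so that only the active copies pay for their payload. The partial transpose is used as in the data hiding proofs of \cite{TDL,EW}.

\begin{lemma}\label{lem:inactive}
For every $T\subseteq[1:n]$,
\begin{equation}
\sum_{i\notin T}\bbP_T(G_i^T=0)\le\frac{2(4n+r|T|)}{k-1}.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $Z$ be the number of $i\notin T$ with $x_i\in\calL_i^T$. The construction is symmetric between the parties, so it is enough to prove that $(k-1)\bbE_TZ\le4n+r|T|$. We condition throughout on $(u_T,x_T,y_T,z_T)$. Write $n'=n-|T|$, $\bu'=u_{T^c}$, $\bx'=x_{T^c}$, and $[\bx';\bu']=\bigotimes_{i\notin T}[x_i;u_i]$.

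\emph{Domination:} Averaging over $y_{T^c}$ and $z_{T^c}$ gives
\begin{equation}\label{eq:law}
\bbP_T(o,\bu',\bx')=(2^kN)^{-n'}\Tr\big[(M_o\otimes M'_o)([\bx';\bu']\otimes\Omega_{\bu'})\big].
\end{equation}
Here $\Omega_{\bu'}$ is the state of all remaining systems. It is a tensor product of $kn$ factors $\omega_b$, of $|T|$ factors $\Phi_z$, and of factors that do not depend on $\bu'$ and are either equal to $\bar\Phi$ or held by a single party. The partial transposes of the factors of the last kind are states. For the others, $F^\Gamma=k\Psi_k$ and $q\Phi_z^\Gamma$ is a Hermitian unitary, so
\begin{equation}\label{eq:pt}
\pm\,\omega_b^\Gamma\le\frac{I+k\Psi_k}{k^2-k},\qquad \pm\,\Phi_z^\Gamma\le\frac Iq .
\end{equation}
The right sides have traces $(k+1)/(k-1)$ and $q$. Two-sided inequalities of this kind can be tensored: if $\pm X\le Y$ and $\pm X'\le Y'$, then
\begin{equation}
2(Y\otimes Y'\mp X\otimes X')=(Y-X)\otimes(Y'\pm X')+(Y+X)\otimes(Y'\mp X')\ge0 .
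\end{equation}
Hence $\Omega_{\bu'}^\Gamma\le\Sigma$ for an operator $\Sigma\ge0$ that does not depend on $\bu'$, and
\begin{equation}\label{eq:trace}
\log\Tr\Sigma=kn\log\frac{k+1}{k-1}+r|T|\le3n+r|T|,
\end{equation}
where the inequality holds because $k\ge4$.

Transpose Bob's systems in both operators inside the trace in \eqref{eq:law}. This preserves the trace, and $(M_o\otimes M'_o)^\Gamma\ge0$. Therefore
\begin{equation}\label{eq:dom}
\bbP_T(o,\bu',\bx')\le2^{-kn'}\Tr\big[V_o\,[\bx';\bu']\big],
\end{equation}
where $V_o\ge0$ is obtained from $N^{-n'}(M_o\otimes M'_o)^\Gamma(I\otimes\Sigma)$ by tracing out the systems on which $\Sigma$ acts. Since $\sum_o(M_o\otimes M'_o)^\Gamma=I$, we have $\sum_o\Tr V_o=\Tr\Sigma$. So the right side of \eqref{eq:dom} equals $\Tr\Sigma$ times a probability distribution $\bar\bbP(o,\bu',\bx')$.

\emph{Exponential bound:} The law $\bar\bbP$ describes the following experiment. Draw $o$ with probability $\Tr V_o/\Tr\Sigma$, and prepare the state $V_o/\Tr V_o$. Measure its registers in increasing order of $i\notin T$, each in a basis $u_i$ chosen uniformly and afresh, with result $x_i$.

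Given everything before step $i$, register $i$ is in some state that does not depend on $u_i$, and the list $\calL_i^T$ is a function of $u_i$ alone. By \eqref{eq:bases}, the conditional probability that $x_i\in\calL_i^T$ is at most $2\cdot2^{-k}$. Each step therefore multiplies the expectation of $2^{(k-1)Z}$ by at most $1+2^{1-k}2^{k-1}=2$. With \eqref{eq:dom} this gives
\begin{equation}
\bbE_T\,2^{(k-1)Z}\le\Tr\Sigma\cdot\bar\bbE\,2^{(k-1)Z}\le2^n\Tr\Sigma .
\end{equation}
Jensen's inequality and \eqref{eq:trace} finish the proof.
\end{IEEEproof}

Lemma~\ref{lem:inactive} allows more exposed copies than there are active ones, so we must also show that the test cannot aim at the active copies. The reason is that activating a copy has almost no effect unless that copy is exposed anyway.

\begin{lemma}\label{lem:swap}
If $n\ge1/h(\delta)$, then for every $T\subseteq[1:n]$,
\begin{equation}
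\sum_{i\notin T}\bbP_{T\cup\{i\}}(G_i^\emptyset=0)\le\sum_{i\notin T}\bbP_T(G_i^T=0)+3q\sqrt{h(\delta)}\,n .
\end{equation}
\end{lemma}

\begin{IEEEproof}
For $i\notin T$ let $v_i=-w_iG_i^T$, so that $|v_i|\le q$. By \eqref{eq:density},
\begin{equation}\label{eq:swap}
\bbP_{T\cup\{i\}}(G_i^\emptyset=0)\le\bbP_{T\cup\{i\}}(G_i^T=0)=1-\bbE_T[(1+w_i)G_i^T]=\bbP_T(G_i^T=0)+\bbE_Tv_i .
\end{equation}
Let $\theta=\sqrt{h(\delta)}/q$. Then $|\theta v_i|\le1/2$, and
\begin{equation}\label{eq:moment}
\bbE_T\prod_{i\notin T}(1+\theta v_i)=\sum_{S\subseteq T^c}\theta^{|S|}\,\bbE_T\prod_{i\in S}v_i\le2^{nh(\delta)}+2^nq^{-2n}\le2^{2nh(\delta)}.
\end{equation}
In the first inequality we bounded each term with $|S|\le\delta n$ by $1$, and each other term by Lemma~\ref{lem:disc}. The second holds because $2^nq^{-2n}\le1$ and $nh(\delta)\ge1$. Now
\begin{align}
\theta\sum_{i\notin T}\bbE_Tv_i&\le\bbE_T\ln\prod_{i\notin T}(1+\theta v_i)+n\theta^2q^2\label{eq:s1}\\
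&\le2nh(\delta)+nh(\delta),\label{eq:s2}
\end{align}
where \eqref{eq:s1} uses $v\le\ln(1+v)+v^2$ for $|v|\le1/2$, and \eqref{eq:s2} uses Jensen's inequality and \eqref{eq:moment}. Divide by $\theta$, and sum \eqref{eq:swap} over $i\notin T$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:without}]
Let $n\ge1/h(\delta)$, and let $J$ be the number of copies that are both active and exposed.

\emph{Few active copies are exposed:} We have
\begin{align}
\bbE J&=\sum_T\bbP(\calT=T)\sum_{i\in T}\bbP_T(G_i^\emptyset=0)\\
&=\frac{\lambda}{1-\lambda}\sum_T\bbP(\calT=T)\sum_{i\notin T}\bbP_{T\cup\{i\}}(G_i^\emptyset=0)\label{eq:j1}\\
&\le\gamma n,\qquad\text{with }\ \gamma=2\lambda\left(\frac{2(4+\lambda r)}{k-1}+3q\sqrt{h(\delta)}\right).\label{eq:j2}
\end{align}
Here \eqref{eq:j1} holds because adding an index to $T$ multiplies $\bbP(\calT=T)$ by $\lambda/(1-\lambda)$, and \eqref{eq:j2} follows from Lemmas~\ref{lem:inactive} and~\ref{lem:swap}, with $\bbE|\calT|=\lambda n$ and $\lambda\le1/2$. Put $b=\min\{2\gamma n,n\}$. By Markov's inequality, $\bbP(J\le b)\ge1/2$.

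\emph{Unexposed copies contribute little:} For each $T$,
\begin{align}
\bbP_T(o\in\calA,\ J\le b)&\le q^b\,\bbE_\emptyset\Big[1(o\in\calA)\prod_{i\in T}(1+w_iG_i^\emptyset)\Big]\label{eq:a1}\\
&=q^b\sum_{S\subseteq T}\bbE_\emptyset\Big[1(o\in\calA)\prod_{i\in S}w_iG_i^\emptyset\Big]\\
&\le q^b\big(2^{nh(\delta)}q^{\delta n}\,\bbP_\emptyset(o\in\calA)+2^nq^{-2n}\big).\label{eq:a2}
\end{align}
To get \eqref{eq:a1}, apply \eqref{eq:density}, bound $1+w_i$ by $q$ for each of the at most $b$ exposed copies in $T$, and drop the condition $J\le b$. The last step is allowed because all factors are nonnegative. To get \eqref{eq:a2}, use $|w_i|\le q$ when $|S|\le\delta n$, and Lemma~\ref{lem:disc} with no active copies otherwise. Averaging over $T$, and noting that $q^b2^nq^{-2n}\le2^{-n}$, we obtain
\begin{equation}\label{eq:final}
\bbP(o\in\calA)-\frac12\le2^{n(2r\gamma+r\delta+h(\delta))}\,\bbP_\emptyset(o\in\calA)+2^{-n}.
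\end{equation}

\emph{Bound on the rate:} Let $0<R<\Esep(\rho)$, and apply \eqref{eq:final} to the tests of Proposition~\ref{prop:test} with $\sigma=\sigma_0$. The left side tends to $1/2$, while $\bbP_\emptyset(o\in\calA)\le2^{1-nR}$. Therefore
\begin{equation}
\Esep(\rho)\le2r\gamma+r\delta+h(\delta)=\frac{8\lambda r(4+\lambda r)}{k-1}+12\lambda rq\sqrt{h(\delta)}+r\delta+h(\delta).
\end{equation}
Neither $r$ nor $q$ depends on $m$, so the last three terms vanish as $m\to\infty$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Set $\lambda=R/c$, so that $\lambda r=2R$. Choose $k$ so large that $\lambda\le1/2$, $h(\lambda)\le\eps$, and $32R(R+2)/(k-1)<\eps$. Then $H(L)=h(\lambda)\le\eps$. Theorem~\ref{thm:with} gives $E_D(\hat\rho)\ge R$, and Theorem~\ref{thm:without} gives $\Esep(\rho)\le\eps$ for all large $m$.
\end{IEEEproof}

\section{Applications}\label{sec:apps}

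\subsection{Two-Way Assisted Quantum Capacity}

Let $Q_2(\calN)$ be the largest rate of ebits per use of a channel $\calN$, when arbitrary LOCC is allowed before, between and after the uses. The next proposition is a failure of edge removal for this capacity: a classical side link of arbitrarily small rate, from inside the channel to the receiver, can have arbitrarily large value.

\begin{proposition}
For every $R>0$ and $\eps>0$ there is a channel $\hat\calN$ whose output includes a classical bit of entropy at most $\eps$, such that $Q_2(\hat\calN)\ge R$, while the channel $\calN$ obtained by discarding this bit has $Q_2(\calN)\le\eps$.
\end{proposition}

\begin{IEEEproof}
We use the correspondence between states and channels from \cite{BDSW}. For a state $\xi_{AB}$, let $\calN_\xi$ prepare $\xi$, perform a Bell measurement on its input and $A$, and output $B$ together with the result. One copy of $\xi$ simulates one use of $\calN_\xi$ by LOCC, so $Q_2(\calN_\xi)\le E_D(\xi)$. Conversely, if Alice sends half of a maximally entangled state, then the parties share $\xi$ up to a unitary on her side, which she can undo once Bob reports the result. Thus $Q_2(\calN_\xi)=E_D(\xi)$. Take $\calN=\calN_\rho$ and $\hat\calN=\calN_{\hat\rho}$ with the states of Theorem~\ref{thm:main}, placing $L$ on Bob's side.
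\end{IEEEproof}

\subsection{Comparison With the Standard Upper Bounds}

The distillable key $K_D$ is at least $E_D$. It is at most the regularized relative entropy of entanglement \cite{HHHOkey} and at most the squashed entanglement \cite{CEHHOR}. The Rains bound of a state $\xi$ is the minimum of the relative entropy $D(\xi\|\zeta)$ over $\zeta\ge0$ with $\|\zeta^\Gamma\|_1\le1$, and it is at least $E_D(\xi)$ \cite{Rains}. All of these quantities stay large when the lock bit is discarded.

\begin{proposition}
The state $\rho$ constructed for Theorem~\ref{thm:main} has $K_D(\rho)\ge2R-\eps$, and its regularized Rains bound is at least $R-\eps$.
\end{proposition}

\begin{IEEEproof}
Measuring $A_3$ and $B_3$ in the computational basis gives both parties the same value $s$. By \cite{DW}, $K_D(\rho)\ge H(s|E)$, where $E$ purifies $\rho$. Dephasing $A_3$ turns $\rho$ into $\sigma_0$, so $H(s|E)=H(\sigma_0)-H(\rho)$. Since the $\tau_u$ have orthogonal supports, $H(\sigma_1)=H(\bar\tau)+2\log N=H(\sigma_0)-r$. Hence
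\begin{equation}
H(\rho)\le\lambda H(\sigma_1)+(1-\lambda)H(\sigma_0)+h(\lambda)=H(\sigma_0)-\lambda r+h(\lambda),
\end{equation}
which proves the first claim. For the second, let $\sigma_T$ be the state of $n$ copies with active set $T$. The same bound on the entropy of a mixture gives, for every admissible $\zeta$,
\begin{equation}
D(\rho^{\otimes n}\|\zeta)\ge\sum_T\bbP(\calT=T)\,D(\sigma_T\|\zeta)-nh(\lambda)\ge n\lambda c-nh(\lambda),
\end{equation}
where we used $D(\sigma_T\|\zeta)\ge E_D(\sigma_T)\ge|T|c$ from Theorem~\ref{thm:with}.
\end{IEEEproof}

\subsection{The Rate Without the Bit Is Never Zero}

One cannot have $E_D(\rho)=0$ in Theorem~\ref{thm:main} once $R$ exceeds $H(L)$. This follows by applying the edge deletion argument of \cite{Gu,KK} to the lock bit itself.

\begin{proposition}\label{prop:zero}
Let $\hat\rho=\sum_lp(l)|l\rangle\langle l|_L\otimes\rho_l$ and $\rho=\sum_lp(l)\rho_l$. If $E_D(\hat\rho)>H(L)$, then $E_D(\rho)>0$.
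\end{proposition}

\begin{IEEEproof}
Choose $\eta>0$ and a rate $R>H(L)+\eta$ that is achievable for $\hat\rho$. For large $n$, there is a sequence $l^n$ of probability at least $2^{-n(H(L)+\eta)}$ on which the protocol has fidelity at least $1/2$. Run the protocol on $\rho^{\otimes n}$, with Alice supplying $l^n$ herself. Its fidelity with $\Psi_K$ is at least $2^{-n(H(L)+\eta)-1}$, which exceeds $1/K$ for large $n$. Every state on $\bbC^K\otimes\bbC^K$ whose fidelity with $\Psi_K$ exceeds $1/K$ has positive distillable entanglement \cite{HH}. Hence so does $\rho$.
\end{IEEEproof}

\section{Conclusions}\label{sec:conclusions}

We have shown that two-way distillable entanglement can be locked by one classical bit, and that the loss can be almost total however large the initial rate. The converse treats shared entanglement as an edge whose removal costs a known exponential factor, and then proves estimates that decay faster than this factor grows. The method may be useful for other problems in which classical communication is free and entanglement is scarce.

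Some questions are left open by this work.
\begin{enumerate}
\item Our states are very large, because $m$ is chosen after all other parameters. How large can the loss from one bit be as a function of the local dimension?
\item The converse uses separability, and not only positivity of the partial transpose, in Lemma~\ref{lem:removal}. Is distillation by operations that preserve positive partial transpose lockable too?
\item The states change with $R$ and $\eps$. Is there a single state for which $o(n)$ bits of help on $n$ copies increase the rate? A positive answer would, by the argument of Proposition~\ref{prop:zero}, refute the exponentially strong converse for two-way distillation.
\end{enumerate}

\appendices

\section{Proof of Proposition~\ref{prop:test}}\label{app:test}

Let $\Lambda_n$ be separable operations achieving rate $R$, and let $K=\lceil2^{nR}\rceil$. Suppose Alice measures her output in a Haar-random basis, Bob measures his in the complex conjugate basis, and they accept if the results agree. The acceptance operator is
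\begin{equation}
\Theta=\frac{I+K\Psi_K}{K+1}.
\end{equation}
Both $\Theta$ and $I-\Theta$ are averages of sums of positive product operators. By Carath\'eodory's theorem, each is a finite sum of such operators. The adjoint of $\Lambda_n$ preserves this property and fixes the identity, so it turns the pair into a separable test on $n$ copies. Since $\Theta\ge\Psi_K$, this test accepts $\rho^{\otimes n}$ with probability tending to $1$. The state $\Lambda_n(\sigma^{\otimes n})$ is separable, so its fidelity with $\Psi_K$ is at most $1/K$. It is therefore accepted with probability at most $2/(K+1)\le2^{1-nR}$.

\section{Proof of Proposition~\ref{prop:bases}}\label{app:bases}

Let $t=2^k$ and $s=\lfloor2N^{3/4}\rfloor$. Take the bases to be the columns of independent Haar-distributed unitaries $U_u$. For $u\ne v$ the matrix $U_u^\dagger U_v$ is Haar distributed, so for fixed unit vectors $\alpha$ and $\beta$,
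\begin{equation}
\bbP\Big(|\langle\alpha|U_u^\dagger U_v|\beta\rangle|>\frac1{2t}\Big)=\Big(1-\frac1{4t^2}\Big)^{N-1}\le e^{-(N-1)/(4t^2)}.
\end{equation}
The unit sphere of $\bbC^s$ has a $1/4$-net with at most $9^{2s}$ points. The norm of an $s\times s$ matrix $X$ is at most twice the maximum of $|\langle\alpha|X|\beta\rangle|$ over this net. By a union bound, the probability that some $s\times s$ submatrix of some $U_u^\dagger U_v$ with $u\ne v$ has norm greater than $1/t$ is at most
\begin{equation}
t^2N^{2s}9^{4s}e^{-(N-1)/(4t^2)},
\end{equation}
which tends to zero as $N\to\infty$. Fix unitaries for which no such submatrix exists.

Given sets $\calL_u$ of size at most $s$, let $V_u$ consist of the columns of $U_u$ indexed by $\calL_u$, and let $V$ be the concatenation of all the $V_u$. The left side of \eqref{eq:bases} is $VV^\dagger$. The matrix $V^\dagger V$ has identity blocks on its diagonal, and its other blocks $V_u^\dagger V_v$ have norm at most $1/t$. Hence $\|VV^\dagger\|=\|V^\dagger V\|\le1+(t-1)/t\le2$.

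\end{document}
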